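\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\fz}{\mathrm{z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\title{The Size Exponent of Planar Branched Polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that self-avoiding branched polymers made of $N$ disks in the plane have a size exponent: there is a number $\nu$ such that the diameter and the radius of gyration are $N^{\nu+o(1)}$ with probability tending to one. The same $\nu$ governs the correlation length. It is unchanged if the disks have unequal sizes or carry an additional repulsive potential. The proof rests on a new correlation inequality: enlarging any one exclusion distance raises the expectation of every plurisubharmonic function of the configuration.
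\end{abstract}

\section{Introduction}\label{sec:intro}

Glue $N$ disks of unit diameter together in the plane, without overlaps, so that the contacts form a tree, and give the contact angles Lebesgue measure. This is the two-dimensional continuum branched polymer, the off-lattice counterpart of lattice trees and polyominoes. In every dimension $d$, two exponents are expected to describe such models for large $N$. The total weight of the polymers should behave as $N^{-\theta}\fz_c^{-N}$, and a typical polymer should have linear size $N^{\nu}$. Neither exponent should depend on microscopic details.

Parisi and Sourlas \cite{PS81} predicted that these exponents can be read off from a model in $d-2$ dimensions. Brydges and Imbrie \cite{BI03a} found an exact version of this reduction, in which the lower-dimensional model is the hard-core gas. For $d=3$ it yields $\theta=\frac32$ and $\nu=\frac12$. For $d=2$ it yields $\theta=1$, but a zero-dimensional gas has no length scale, and $\nu$ is left undetermined \cite{BI03b}. Kenyon and Winkler \cite{KW09} list the diameter of the planar polymer as an open problem. No exact value of $\nu$ is available, so its existence cannot be settled by computing it. We prove here that $\nu$ exists and that it is common to a large family of planar models.

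\bigskip
{\bf The Model.}
Fix \emph{exclusion distances} $r=(r_{ij})_{1\le i<j\le N}$, all positive. A configuration consists of a tree $T$ on $\{1,\dots,N\}$ and positions $y\in\CC^N/\CC$ of the monomers, taken modulo translation. Write $y_{ij}=y_i-y_j$. For $ij\in T$ we put $y_{ij}=r_{ij}\ee^{\ii\theta_{ij}}$, and we define
\begin{equation}\label{eq:mu}
\mu_r(\Phi)=\sum_T\int\prod_{ij\in T}\frac{d\theta_{ij}}{2\pi}
\prod_{ij\notin T}\one\{|y_{ij}|\ge r_{ij}\}\;\Phi .
\end{equation}
Dimensional reduction \cite{BI03a,KW09} gives
\begin{equation}\label{eq:mass}
\mu_r(1)=(N-1)!\qquad\text{for every } r .
\end{equation}
Let $\PP_r=\mu_r/(N-1)!$, with expectation $\EE_r$. When all $r_{ij}=1$ we write $\PP_N$, $\EE_N$ and speak of the \emph{unit polymer}. The diameter $D$ and the radius of gyration $R$ are given by
\[
D=\max_{i,j}|y_{ij}|,\qquad R^2=\frac1{2N^2}\sum_{i,j}|y_{ij}|^2 .
\]

The main result is the following.

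\begin{theorem}\label{thm:main}
There is a number $\nu\in[\frac12,1]$ such that, for every $\eps>0$,
\[
\lim_{N\to\infty}\PP_N\bigl(N^{\nu-\eps}\le R\le D\le N^{\nu+\eps}\bigr)=1 .
\]
Moreover $\PP_N(D>N^{\nu+\eps})\le\exp(-N^{\eps/2})$ for large $N$. Consequently $\EE_ND^p$ and $\EE_NR^p$ are $N^{p\nu+o(1)}$ for every $p>0$.
\end{theorem}

{\bf A Correlation Inequality.}
A continuous function on a complex vector space is \emph{plurisubharmonic} if it is subharmonic on every complex line. Convex functions such as $D$, $R^2$ and $(D-t)_+$ are plurisubharmonic, and so is $\log\max(a,D)$ for $a>0$.

\begin{theorem}\label{thm:mono}
If $r_{ij}\le r'_{ij}$ for all $i,j$, then $\mu_r(\Phi)\le\mu_{r'}(\Phi)$ for every continuous plurisubharmonic function $\Phi$ on $\CC^N/\CC$.
\end{theorem}

The choice $\Phi=\pm1$ shows that the total mass does not depend on $r$. Thus planar dimensional reduction is a case of equality in Theorem~\ref{thm:mono}.

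We use the inequality to change scale. Select $K$ of the $N$ monomers and enlarge their mutual exclusion distances to a little more than the size of a polymer with $N/K$ monomers. By Theorem~\ref{thm:mono} the polymer can only swell. Once swollen, it is with high probability a magnified polymer of $K$ monomers, each carrying an independent small polymer. The size is therefore nearly submultiplicative in $N$.

\bigskip
{\bf A Generalization: Unequal Disks and Repulsive Potentials.}

\begin{theorem}\label{thm:univ}
For each $N$ let $r$ be an array with $\max r_{ij}\le N^{o(1)}$. Suppose there is a set $S$ of $N^{1-o(1)}$ monomers with $\min_{i,j\in S}r_{ij}\ge N^{-o(1)}$. Then under $\PP_r$ the ratio $\log D/\log N$ converges in probability to the number $\nu$ of Theorem~\ref{thm:main}.
\end{theorem}

The hypotheses hold almost surely for disks with independent, identically distributed positive radii having moments of all orders. They also cover the polymers of \cite{BI03b}, which have the weight
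\[
\prod_{ij\in T}2U'(|y_{ij}|^2)\,d^2y_{ij}\prod_{ij\notin T}U(|y_{ij}|^2),
\]
provided $U$ is nondecreasing, vanishes near $0$, and tends to $1$ faster than any power. Indeed, this weight is $(2\pi)^{N-1}$ times the average of $\mu_r$ over independent variables $r_{ij}^2$ with distribution function $U$. By \eqref{eq:mass}, the normalized law is the same average of $\PP_r$.

\bigskip
{\bf The Green's Function and the Correlation Length.}
The critical activity is $\fz_c=1/2\pi$. For $\fz=\fz_c\ee^{-\delta}$ with $\delta>0$, the two-point Green's function of \cite{BI03a} is the measure given by
\begin{equation}\label{eq:green}
\int f(y)\,G(dy;\fz)=\frac1{2\pi}\sum_{N\ge1}\frac{\ee^{-\delta N}}{N}\,\EE_N\sum_{i,j}f(y_{ij}).
\end{equation}
Let $1/\xi(\fz)$ be the supremum of the $\kappa$ for which $\int\ee^{\kappa|y|}G(dy;\fz)<\infty$. This equals the pointwise exponential decay rate of $G$ whenever that rate exists.

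\begin{theorem}\label{thm:xi}
As $\fz\nearrow\fz_c$, we have $\xi(\fz)=(\fz_c-\fz)^{-\nu+o(1)}$, with the same $\nu$.
\end{theorem}

\section{Background and Relation to Earlier Work}\label{sec:background}

{\bf The planar exponent.}
The Parisi--Sourlas relation $(d-2)\nu=\theta-1$ says nothing about $\nu$ at $d=2$. Conformal invariance, which predicts most planar exponents, is believed to fail for branched polymers \cite{MD93}. What is known about the value is numerical: enumerations of lattice animals give $\nu\approx0.64115$ \cite{JG00}, and simulations agree \cite{HNG05}.

Rigorous results on $\nu$ have come from situations in which its value can be found. Hara and Slade \cite{HS92} obtained $\nu=\frac14$ for lattice trees in high dimensions. For $d=3$, the correlation length is computed in \cite{BI03b}, and Kenyon and Winkler \cite{KW09} showed that the expected diameter has order $N^{1/2}$. Theorem~\ref{thm:main} is closer in kind to the existence of the growth exponent of three-dimensional loop-erased walk \cite{Koz07,Shi18}, although the methods are unrelated. We know of no earlier proof that $\nu$ exists for an undirected planar model of uniformly weighted self-avoiding trees.

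\bigskip
{\bf Dependence on the radii.}
The invariance \eqref{eq:mass} is implicit in \cite{BI03a}. Kenyon and Winkler made it explicit and explained it by a cancellation among the trees obtained by opening a cycle. Our variation formula, Lemma~\ref{lem:var}, is that cancellation with an observable inserted. The device of shrinking a disk until it becomes a leaf is also theirs. Polymers associated with hyperplane arrangements were introduced by M\'esz\'aros and Postnikov \cite{MP13} and studied further by Helmuth \cite{Hel16}. We need this generality because the induction that proves Theorem~\ref{thm:mono} does not stay within the class of graphs.

Corollary~\ref{cor:two}(a) is the fixed-$N$ form of a Ward identity in \cite{BI03b}. Replacing groups of monomers by larger ones is the blob picture of polymer physics \cite{dG79}. Subadditivity with error terms goes back to de Bruijn and Erd\H{o}s \cite{dBE52}, and joining polymers by sliding them into contact was used by Madras \cite{Mad95}. The main new ingredient is the positivity statement, Theorem~\ref{thm:pos}.

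\bigskip
{\bf Limitations.}
We do not determine $\nu$, nor do we prove that it lies strictly between $\frac12$ and $1$. We obtain no scaling limit. The argument needs both the hard core and the matching of bond weights to repulsion that underlies dimensional reduction, so it does not apply to lattice trees.

\section{Stretching One Bond}\label{sec:stretch}

Let $V$ be a finite-dimensional complex vector space and let $(\ell_e)_{e\in E}$ be a finite family of nonzero linear forms on $V$. A subset $T\subset E$ is a \emph{basis} if $(\ell_e)_{e\in T}$ is a basis of the dual space. Write
\[
\ell_e=\exp(s_e+\ii\theta_e).
\]
Each basis $T$ supplies coordinates $(s_e,\theta_e)_{e\in T}$ away from the hyperplanes $\ell_e=0$. For $e\in T$, let $X_e^T$ be the vector field $\partial/\partial s_e$ in these coordinates.

For each $e$ choose a smooth nondecreasing function $u_e$ on $\RR$, equal to $0$ near $-\infty$ and to $1$ near $+\infty$. Then $u_e(s_e)$ and $u'_e(s_e)$ are smooth on all of $V$. Put
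\[
dm_T=\prod_{e\in T}\frac{ds_e\,d\theta_e}{2\pi},\qquad
w_T=\prod_{e\in T}u_e'(s_e)\prod_{e\notin T}u_e(s_e),
\]
and define, with sums running over bases,
\[
\mu_u(\Phi)=\sum_T\int\Phi\,w_T\,dm_T,\qquad
B_e(\Phi)=\sum_{T\ni e}\int (X_e^T\Phi)\,w_T\,dm_T .
\]

\begin{lemma}[Variation formula]\label{lem:var}
Let $\Phi$ be smooth away from the hyperplanes. If one function $u_e(s)$ is replaced by $u_e(s-a)$, then $\frac{d}{da}\mu_u(\Phi)=B_e(\Phi)$.
\end{lemma}

\begin{theorem}[Positivity]\label{thm:pos}
If $\Phi$ is smooth and plurisubharmonic on $V$, then $B_e(\Phi)\ge0$ for every $e\in E$.
\end{theorem}

These are proved in Sections~\ref{sec:var} and~\ref{sec:pos}. For polymers we take $V=\CC^N/\CC$ and $\ell_{ij}=y_{ij}$. The bases are then the trees, and $X^T_{ij}$ lengthens the bond $ij$ while the other bonds of $T$ are held fixed.

\medskip
\noindent\emph{Proof of Theorem~\ref{thm:mono}:}
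In the polymer case, $\mu_u$ is the average of $\mu_r$ over independent variables $\log r_{ij}$ with distribution functions $u_{ij}$. For $ij\notin T$, the equation $|y_{ij}|=r_{ij}$ holds only on a null set of angles. Hence $\mu_r(\Phi)$ is continuous in $r$ whenever $\Phi$ is continuous on configurations of distinct points. Fix one smooth step $u$ as above and take $u_{ij}(s)=u((s-\log r_{ij})/\tau)$. It follows that
\begin{equation}\label{eq:hard}
\mu_u(\Phi)\longrightarrow\mu_r(\Phi)\qquad(\tau\searrow0).
\end{equation}
For smooth plurisubharmonic $\Phi$, the left side is nondecreasing in each $r_{ij}$ by Lemma~\ref{lem:var} and Theorem~\ref{thm:pos}. By mollification, a continuous plurisubharmonic function is a locally uniform limit of smooth ones. \qed

\medskip
Suppose all exclusion distances of one monomer equal $\tau$, where $2\tau$ is less than every other exclusion distance. That monomer must be a leaf, and it may be attached to any other monomer at any angle. Integrating it out gives $N-1$ times the measure of the remaining monomers. This recovers \eqref{eq:mass} by induction. Shrinking and removing monomers one at a time, we also obtain the following.

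\begin{corollary}\label{cor:subset}
Let $r'$ be an array on a subset $S$ of the monomers, with $r'_{ij}\le r_{ij}$ on $S$. Then $\EE_{r'}\Phi\le\EE_r\Phi$ for every continuous plurisubharmonic $\Phi$ on $\CC^S/\CC$. In particular, $\EE_N(D-t)_+$ is nondecreasing in $N$ for every $t\ge0$.
\end{corollary}

\section{A Submultiplicative Bound for the Diameter}\label{sec:sub}

{\bf Clusters.}
Fix $2\le K\le N$ and $\rho\ge1$. Let $r_{ij}=\rho$ if $i,j\le K$, and $r_{ij}=1$ otherwise. We compare $\PP_r$ with the law $\QQ$ of the following construction.
\begin{enumerate}
\item Choose positive integers $n_1,\dots,n_K$ with sum $N$, uniformly. Then choose uniformly a partition of the labels into sets $S_i$ with $i\in S_i$ and $|S_i|=n_i$.
\item Place the monomers $1,\dots,K$ according to $\PP_K$, dilated by the factor $\rho$. Call this the \emph{skeleton}.
\item For each $i\le K$ take an independent unit polymer on $S_i$, the $i$th \emph{cluster}, and translate it so that monomer $i$ is at its place in the skeleton.
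\end{enumerate}
The partial sums of the $n_i$ form a uniform $(K-1)$-subset of $\{1,\dots,N-1\}$, and the $n_i$ are exchangeable. So for integers $m\ge1$,
\begin{equation}\label{eq:sizes}
\QQ(n_i>m)\le\exp\bigl(-m(K-1)/N\bigr).
\end{equation}
Let $\mathcal A$ be the event that distinct clusters are at distance at least $1$. Let $\mathcal T$ be the event that $T$ restricted to $\{1,\dots,K\}$ is connected.

\begin{lemma}\label{lem:cluster}
$\PP_r(\,\cdot\,\cap\mathcal T)=\QQ(\,\cdot\,\cap\mathcal A)$.
\end{lemma}

\noindent\emph{Proof:}
On $\mathcal T$, deleting the bonds between monomers $1,\dots,K$ leaves one subtree for each of them. The constraints in \eqref{eq:mu} are those within the skeleton, those within the clusters, and $\mathcal A$. Before $\mathcal A$ is imposed, a given partition has mass $(K-1)!\prod(n_i-1)!$ by \eqref{eq:mass}. There are $(N-K)!/\prod(n_i-1)!$ partitions with given sizes. After division by $(N-1)!$, each choice of sizes has weight $1/\binom{N-1}{K-1}$, as it does under $\QQ$. \qed

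\medskip
The case $K=2$ gives two identities for the unit polymer. Let $n_1$ be uniform on $\{1,\dots,N-1\}$. Given $n_1$, let $A_1,A_2\subset\CC$ be the point sets of independent unit polymers with $n_1$ and $N-n_1$ monomers, each with its first monomer at the origin.

\begin{corollary}\label{cor:two}
Let $N\ge2$.

{\rm(a)} For $t\ge1$, $\PP_N(|y_{12}|>t)=\PP\bigl(\dist(A_1,A_2+t)<1\bigr)$.

{\rm(b)} Under $\PP_N$, the width of $\{y_1,\dots,y_N\}$ in the direction perpendicular to $y_{12}$ has the same law as the diameter of $\im A_1\cup\im A_2$.
\end{corollary}

\noindent\emph{Proof:}
Take $K=2$ and $\rho=t$. The clusters have rotation-invariant laws, so under $\QQ$ we may assume that $y_{21}=t$. Lemma~\ref{lem:cluster} gives $\PP_r(12\notin T)=\QQ(\mathcal A^c)$. By \eqref{eq:mu} and \eqref{eq:mass}, the left side equals $\PP_N(12\notin T,\ |y_{12}|\ge t)=\PP_N(|y_{12}|>t)$. This is (a).

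For (b), let $h_j=\im(y_{j1}\bar y_{21})/|y_{21}|$. If $12\in T$, the field $X_{12}^T$ moves each monomer parallel to $y_{21}$, so $X_{12}^Th_j=0$. By Lemma~\ref{lem:var} and \eqref{eq:hard}, the law of $(h_j)$ under $\PP_r$ does not depend on $t$. For $t=1$ we have $\PP_r=\PP_N$. For $t>N$ the event $\mathcal A$ is certain, and $\PP_r=\QQ$. \qed

\bigskip
{\bf Cutting.}
A \emph{$k$-cutting} of a polymer is the collection of $k$ \emph{pieces} left by deleting $k-1$ of its bonds. Each piece $P$ is a polymer, and $|P|$ denotes its number of monomers.

\begin{lemma}\label{lem:cut}
Let $f,g\ge0$ be functions of a unit polymer that do not depend on the labels and vanish when there are more than $m$ monomers. Then, with $\mathcal C$ running over the $k$-cuttings,
\[
\EE_N\sum_{\mathcal C}\sum_{P\in\mathcal C}g(P)\prod_{P'\in\mathcal C\setminus\{P\}}f(P')
\le N(4m)^{k-1}\!\!\sum_{n_1+\dots+n_k=N}\!\!\EE_{n_1}g\prod_{i=2}^k\EE_{n_i}f .
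\]
For $m=N$ the right side is at most $(4N^2)^k(\max_{n\le N}\EE_ng)(\max_{n\le N}\EE_nf)^{k-1}$.
\end{lemma}

\noindent\emph{Proof:}
The pieces are the vertices of a tree. Number them by a depth-first search starting at $P$, and let $\pi(i)<i$ be the parent of the $i$th piece. There are at most $4^{k-1}$ such maps $\pi$. Fix $\pi$ and the sizes $n_i$. The labels can be distributed in $N!/\prod n_i!$ ways, and the ends of the deleted bonds can be chosen in $\prod_{i\ge2}n_in_{\pi(i)}$ ways. Drop all constraints between different pieces. The angle of each deleted bond then integrates to $1$, and the $i$th piece gives $(n_i-1)!$ times the expectation of $g$ or $f$. After division by $(N-1)!$, the numerical factor is $(N/n_1)\prod_{i\ge2}n_{\pi(i)}\le Nm^{k-1}$. \qed

\medskip
For $N\ge2$ define the length
\begin{equation}\label{eq:L}
L(N)=\min\bigl\{t\ge1:\ \EE_N(D-t)_+\le N^{-5}\bigr\}.
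\end{equation}
Every unit polymer has $D\le N$, and $N\le(2D+1)^2$ by comparison of areas. Hence $\frac12\sqrt N-1\le L(N)\le N$.

\begin{lemma}\label{lem:tail}
For $n\le N$ and every integer $k\ge1$, $\ \PP_n\bigl(D\ge4kL(N)\bigr)\le N^{-k}$.
\end{lemma}

\noindent\emph{Proof:}
Write $L=L(N)$. Corollary~\ref{cor:subset} and Markov's inequality give $\PP_j(D\ge L+1)\le N^{-5}$ for all $j\le N$. Suppose two monomers are at distance at least $4kL\ge k(L+3)$. Follow the path between them until it first reaches distance at least $L+1$ from its starting point. Delete the next bond and start again. Successive starting points are less than $L+3$ apart, so $k-1$ deletions produce a $k$-cutting in which every piece has diameter at least $L+1$. By Lemma~\ref{lem:cut}, the probability that such a cutting exists is at most $(4N^2\cdot N^{-5})^k\le N^{-k}$. \qed

\bigskip
{\bf Change of scale.}

\begin{theorem}\label{thm:sub}
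Let $N\ge2$. Let $K,m\ge N^{1/4}$ be integers with $K\le N$ and $m(K-1)\ge10N\log N$. Then, with $C_0=10^5$,
\[
L(N)\le C_0\,L(K)\,L(m).
\]
\end{theorem}

\noindent\emph{Proof:}
Use the cluster construction with $\rho=321L(m)$. We may assume $\rho\le N$, since $L(N)\le N$. By \eqref{eq:sizes} and Lemma~\ref{lem:tail} with $k=40$, a given cluster has diameter at least $160L(m)$ with $\QQ$-probability at most $2N^{-10}$. Likewise the skeleton has diameter at least $160\rho L(K)$ with probability at most $N^{-10}$.

If none of these events occurs, distinct clusters are at distance at least $\rho-320L(m)\ge1$, and
\[
D\le t:=161\rho L(K).
\]
Thus $\QQ(\{D\le t\}\cap\mathcal A)\ge1-3N^{-9}$, and Lemma~\ref{lem:cluster} gives $\PP_r(D>t)\le3N^{-9}$. Under $\PP_r$ we always have $D\le N\rho\le N^2$. By Theorem~\ref{thm:mono},
\[
\EE_N(D-t)_+\le\EE_r(D-t)_+\le3N^{-7}\le N^{-5}.
\]
Hence $L(N)\le t$. \qed

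\begin{corollary}\label{cor:nu}
The limit $\nu=\lim_{N\to\infty}\log L(N)/\log N$ exists and lies in $[\frac12,1]$.
\end{corollary}

\noindent\emph{Proof:}
Let $\underline\nu$ and $\overline\nu$ be the lower and upper limits. Both lie in $[\frac12,1]$. Given $\eps>0$, choose a large $N_0$ with $L(N_0)\le N_0^{\underline\nu+\eps}$, and set $N_{j+1}=\lfloor N_j^2/(40\log N_j)\rfloor$. Theorem~\ref{thm:sub} with $K=m=N_j$ gives $C_0L(N_{j+1})\le(C_0L(N_j))^2$, so
\[
\log L(N_j)\le2^j\log\bigl(C_0L(N_0)\bigr).
\]
The numbers $a_j=\log N_j$ satisfy $2a_j-\log(80a_j)\le a_{j+1}\le2a_j$. Therefore
\[
2^{-j}a_j\ge a_0-\sum_{i\ge0}2^{-i-1}\log(80\cdot2^ia_0)=a_0-\log(160a_0).
\]
If $N_0$ is large enough, it follows that $L(N_j)\le N_j^{\underline\nu+2\eps}$ for every $j$.

Now let $N$ be any large integer. Since $N_{j+1}\le N_j^2$, some $N_j$ equals $N^x$ with $\frac13\le x\le\frac23$. Apply Theorem~\ref{thm:sub} with $K=N_j$ and $m=\lceil20N\log N/K\rceil$:
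\[
\frac{\log L(N)}{\log N}\le x(\underline\nu+2\eps)+(1-x)\overline\nu+o(1).
\]
As $x\ge\frac13$, taking the upper limit forces $\overline\nu\le\underline\nu+2\eps$. \qed

\medskip
Combining this with Lemma~\ref{lem:tail}, we find for each $\eps>0$ a constant $c>0$ such that
\begin{equation}\label{eq:upper}
\PP_n\bigl(D\ge\lambda n^{\nu+\eps}\bigr)\le2\ee^{-c\lambda}\qquad(n\ge1,\ \lambda>0).
\end{equation}

\section{Proof of the Main Results}\label{sec:main}

The length $L(N)$ is an extreme quantile of the diameter. It remains to show that typical polymers are almost as large. Constants $C,c$ below do not depend on $N$.

The tree of a unit polymer has degrees at most $6$. If it has $n\ge2$ vertices, then the largest branch at a centroid has between $(n-1)/6$ and $n/2$ vertices. So some bond splits the tree into two parts, each with at least $n/12$ vertices. Given $m\ge1$, we keep splitting in this way every piece that has more than $m$ monomers. We call the result the \emph{$m$-splitting}. If $n\ge m$, all its pieces have between $m/12$ and $m$ monomers.

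Fix $\eps>0$ and $N$. Call a unit polymer with at most $N$ monomers \emph{regular} if, for every $m\ge1$, all pieces of its $m$-splitting have diameter at most $N^\eps m^\nu$.

\begin{lemma}\label{lem:reg}
The quantity $\eta_N=\max_{n\le N}\PP_n(\text{not regular})$ tends to zero faster than any power of $N$.
\end{lemma}

\noindent\emph{Proof:}
Each split multiplies the size by at most $\frac{11}{12}$. So a piece of any $m$-splitting is also a piece of a $k$-cutting with $k\le k_0:=1+\lceil12\log N\rceil$. Apply the last assertion of Lemma~\ref{lem:cut} with $f=1$ and with $g(P)$ the indicator that $P$ has diameter greater than $N^\eps|P|^\nu$. By \eqref{eq:upper}, $\EE_ng\le2\exp(-cN^{\eps/2})$ for $n\le N$. Hence $\eta_N\le2k_0(4N^2)^{k_0}\exp(-cN^{\eps/2})$. \qed

\medskip
For $x\ge N^\eps$ put $m(x)=(xN^{-\eps})^{1/\nu}$. The $m(x)$-splitting shows that a regular polymer has two properties.
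\begin{itemize}
\item[(i)] Its points are covered by at most $1+12N/m(x)$ disks of radius $x$.
\item[(ii)] If $D\ge4x$, then at least $(m(x)/12)^2$ pairs $i,j$ have $|y_{ij}|\ge2x$.
\end{itemize}
For (ii), use the two pieces containing a pair of monomers at distance $D$.

\begin{lemma}\label{lem:lower}
For every $\delta>0$ and all large $N$, $\ \PP_N(D\ge N^{\nu-\delta})\ge N^{-\delta}$.
\end{lemma}

\noindent\emph{Proof:}
If $\nu=\frac12$ this follows from $N\le(2D+1)^2$. So assume $\nu>\frac12$, and take $\delta<\frac18$. Put
\[
p(t)=\max_{n\le N}\PP_n(D\ge t),\quad x=N^{\nu-\delta},\quad
\gamma=\delta\Bigl(2-\frac1\nu\Bigr)\in(0,\delta],\quad \eps=\frac\gamma{40}.
\]
We claim that $p(x)>N^{-\delta}$ for all large $N$. Suppose instead that $p(x)\le N^{-\delta}$. Let $2\le n\le N$ and $t\ge N^{\nu-2\eps}$.
\begin{enumerate}
\item We have $m(t)\ge N^{1-6\eps}$. By (ii) and the symmetry of the labels,
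\[
\PP_n(D\ge4t)\le144N^{12\eps}\,\PP_n(|y_{12}|>t)+\eta_N .
\]
\item Let $A_1,A_2$ be as in Corollary~\ref{cor:two}, with $n$ monomers in total. Let $v$ be independent of them and uniform on the annulus $t/2\le|v|\le t$. The left side of Corollary~\ref{cor:two}(a) is nonincreasing in $t$, so rotation invariance gives
\[
\PP_n(|y_{12}|>t)\le\PP\bigl(\dist(A_1,A_2+v)<1\bigr).
\]
\item On the last event, one of the two sets has diameter at least $t/5$. At the cost of a factor $2$, assume it is $A_1$. Then either $A_2$ has diameter at least $x$, or $v$ lies within distance $x+1$ of $A_1$. Given $A_1$, the first alternative has probability at most $p(x)\le N^{-\delta}$. If $A_1$ is regular, then by (i) the second has probability at most
\[
C\,\frac N{m(x)}\,\frac{x^2}{t^2}\le CN^{(\delta+\eps)/\nu-2\delta+4\eps}\le CN^{6\eps-\gamma}.
\]
\end{enumerate}
Together these steps give $p(4t)\le CN^{18\eps-\gamma}p(t/5)+CN^{12\eps}\eta_N$. Thus, for large $N$,
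\[
p(20t)\le N^{-\gamma/2}p(t)+N^{-8}\qquad\text{for all } t\ge N^{\nu-2\eps}.
\]
Iterating $J=\lceil14/\gamma\rceil$ times, we get $p(20^JN^{\nu-2\eps})\le N^{-6}$. Since $D\le N$, this implies $L(N)\le20^JN^{\nu-2\eps}$, which contradicts Corollary~\ref{cor:nu} for large $N$. The claim follows.

The claim and Corollary~\ref{cor:subset} give $\EE_ND\ge N^{\nu-2\delta}$. On the other hand, by \eqref{eq:upper},
\[
\EE_ND\le N^{\nu-3\delta}+N^{\nu+\delta}\,\PP_N(D\ge N^{\nu-3\delta})+o(1).
\]
Hence $\PP_N(D\ge N^{\nu-3\delta})\ge\frac12N^{-3\delta}$ for large $N$. As $\delta$ is arbitrarily small, the lemma is proved. \qed

\medskip
\noindent\emph{Proof of Theorem~\ref{thm:main}:}
The upper bound on $D$ follows from \eqref{eq:upper}, applied with $\eps/3$. For the lower bound we amplify Lemma~\ref{lem:lower} by means of Corollary~\ref{cor:two}(b).

Fix $\beta\in(0,\frac1{20})$ and $\eps\in(0,\frac18)$, and let $q_n(t)=\PP_n(D\ge t)$. By rotation invariance, a unit polymer with $k$ monomers has vertical width at least $\beta t$ with probability at least $(1-\beta)q_k(t)$. In Corollary~\ref{cor:two}(b) with $n$ monomers, both sets have at least $\beta n$ monomers with probability at least $1-4\beta$, and they are independent given their sizes. The diameter is at least any width. So, with $\sigma=\min_{\beta n\le k\le n}q_k(t)$,
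\begin{equation}\label{eq:boost}
q_n(\beta t)\ge(1-5\beta)\,\sigma(2-\sigma)\ge\min\{(1+\beta)\sigma,\ 1-10\beta\}.
\end{equation}

Let $b=\log(1/\beta)/\log(1+\beta)$, and choose $\delta>0$ with $(2b+1)\delta<\eps$. Set
\[
J=\Bigl\lceil\frac{\delta\log N}{\log(1+\beta)}\Bigr\rceil,\qquad
t=(\beta^JN)^{\nu-\delta},\qquad
\sigma_j=\min_{\beta^{J-j}N\le n\le N}q_n(\beta^jt).
\]
Then $\beta^J\ge\beta N^{-b\delta}$, so $\beta^JN\to\infty$, and Lemma~\ref{lem:lower} gives $\sigma_0\ge N^{-\delta}$. By \eqref{eq:boost}, $\sigma_{j+1}\ge\min\{(1+\beta)\sigma_j,1-10\beta\}$ for $j<J$. Hence $q_N(\beta^Jt)=\sigma_J\ge1-10\beta$. For large $N$ we have $\beta^Jt\ge\beta^{2J}N^{\nu-\delta}\ge N^{\nu-\eps}$. Since $\beta$ is arbitrary,
\[
\PP_N(D\ge N^{\nu-\eps})\longrightarrow1 .
\]
Finally, a regular polymer with $D\ge N^{\nu-\eps}$ has $R\ge cN^{\nu-5\eps}$, by (ii) with $x=\frac14N^{\nu-\eps}$. The statement about moments follows because $R\le D\le N$. \qed

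\medskip
\noindent\emph{Proof of Theorem~\ref{thm:univ}:}
Let $Y=\log D/\log N-\nu$. Theorem~\ref{thm:mono} and scaling give
\[
\EE_rD\le(\max r_{ij})\,\EE_ND\le N^{\nu+o(1)}.
\]
By Jensen's inequality, $N^{\EE_rY_+}\le1+N^{-\nu}\EE_rD$, so $\EE_rY_+\to0$.

Let $a=\min_{i,j\in S}r_{ij}$, and let $D_S$ be the diameter of the monomers in $S$. Apply Corollary~\ref{cor:subset} with $r'_{ij}=a$ and $\Phi=\log\max(a,D_S)$. Together with Theorem~\ref{thm:main}, this gives
\[
\EE_r\log D\ge\log a+\EE_{|S|}\log D\ge(\nu-o(1))\log N .
\]
Thus $\liminf\EE_rY\ge0$, and so $\EE_r|Y|=2\EE_rY_+-\EE_rY\to0$. \qed

\medskip
\noindent\emph{Proof of Theorem~\ref{thm:xi}:}
Fix a small $\eps>0$, and let $\delta$ in \eqref{eq:green} tend to $0$.

For the upper bound on $\xi$, put $m=\lceil\delta^{-1-\eps}\rceil$ and $\kappa=m^{-\nu-\eps}$. By \eqref{eq:upper}, $\EE_n\ee^{\kappa(D+1)}\le2$ for all $n\le m$ once $m$ is large. For $N\ge m$, the $m$-splitting has at most $12N/m$ pieces $P$, and $D\le\sum_P(D(P)+1)$. Lemma~\ref{lem:cut}, with $f=g=\ee^{\kappa(D+1)}\one\{|P|\le m\}$, gives
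\[
\EE_N\ee^{\kappa D}\le\sum_{k\le12N/m}N(8m^2)^k\le12N^2\ee^{\delta N/2}
\]
for small $\delta$. Hence $\int\ee^{\kappa|y|}G(dy;\fz)<\infty$, and $\xi\le m^{\nu+\eps}$.

For the lower bound, put $m=\lceil1/\delta\rceil$ and $x=m^{\nu-\eps}$. By Theorem~\ref{thm:main} and rotation invariance, a unit polymer with $m$ monomers has horizontal width at least $x$ with probability at least $\frac12$. Take such polymers $P_1,\dots,P_k$ on label sets that partition $\{1,\dots,km\}$, and take $h_1,\dots,h_{k-1}\in[0,\frac12]$. Once $P_j$ is placed, put $P_{j+1}$ far to its right, with its leftmost monomer higher by $h_j$ than the rightmost monomer of $P_j$. Slide it to the left until it first touches $P_j$, and add a bond at the contact.

The horizontal ranges of $P_1,\dots,P_k$ are disjoint and in order, and nonconsecutive pieces are more than $x\ge1$ apart. So the result is a unit polymer with $D\ge kx$, and it determines the $P_j$ and the $h_j$. For a given touching pair, $h_j$ differs by a constant from the sine of the angle $\theta_j$ of the new bond, so $|d\theta_j|\ge|dh_j|$. Therefore
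\[
(km-1)!\;\PP_{km}(D\ge kx)\ge\frac{(km)!}{m!^k}\Bigl(\frac{(m-1)!}2\Bigr)^k(4\pi)^{-(k-1)}\ge\frac{(km)!}{(8\pi m)^k}.
\]
With $f=\ee^{\kappa|y|}$, the series \eqref{eq:green} thus diverges when $\kappa x\ge\delta m+\log(8\pi m)$. Hence $\xi\ge m^{\nu-\eps}/(2+\log(8\pi m))$. Since $\eps$ is arbitrary and $\fz_c-\fz\sim\fz_c\delta$, the theorem follows. \qed

\section{Proof of the Variation Formula}\label{sec:var}

We return to the setting of Section~\ref{sec:stretch} and fix $e\in E$. Let $\hat w_T$ be $w_T$ with its factor $u_e$ or $u_e'$ omitted. For a basis $T\ni e$, write $\nabla=(\partial/\partial s_e,\partial/\partial\theta_e)$ in the coordinates of $T$. For a basis $T\not\ni e$, let $H(T)\subset T$ be the set of $f$ such that $\ell_f$ has a nonzero coefficient when $\ell_e$ is expanded in that basis. For polymers, $H(T)$ is the path in $T$ joining the two ends of $e$.

\begin{lemma}[Exchange identity]\label{lem:exchange}
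For smooth $\Psi$, as measures on the complement of the hyperplanes,
\begin{equation}\label{eq:exchange}
\sum_{T\ni e}\nabla\Psi\cdot\nabla\hat w_T\;dm_T
=\sum_{T\not\ni e}\Bigl(\sum_{f\in H(T)}X_f^T\Psi\Bigr)\hat w_T\,dm_T .
\end{equation}
\end{lemma}

\noindent\emph{Proof:}
Let $T\ni e$, and consider a complex line on which the forms $\ell_h$, $h\in T\setminus\{e\}$, are constant. For $f\notin T$, the form $\ell_f$ is nonconstant on this line exactly when $T'=(T\setminus\{e\})\cup\{f\}$ is a basis. The product rule gives
\[
\nabla\hat w_T=\sum_f\hat w_{T'}\,\nabla s_f,
\]
where the sum runs over these $f$. On the line, both $s_e+\ii\theta_e$ and $s_f+\ii\theta_f$ are local holomorphic coordinates. In two real dimensions, the scalar product of two gradients times the area element is conformally invariant. Computing it in the second coordinate, we get
\[
\nabla\Psi\cdot\nabla s_f\;dm_T=X_f^{T'}\Psi\;dm_{T'} .
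\]
Finally, $(T,f)\mapsto(T',f)$ is a bijection onto the pairs with $e\notin T'$ and $f\in H(T')$. \qed

\medskip
\noindent\emph{Proof of Lemma~\ref{lem:var}:}
It suffices to differentiate at $a=0$. All integrands have compact support away from the hyperplanes, and
\[
\frac d{da}\mu_u(\Phi)=-\sum_{T\ni e}\int u_e''\,\Phi\,\hat w_T\,dm_T-\sum_{T\not\ni e}\int u_e'\,\Phi\,\hat w_T\,dm_T .
\]
Integrate the first sum by parts in $s_e$. The right side becomes
\[
B_e(\Phi)+\int u_e'\,\Phi\,\Bigl[\sum_{T\ni e}\frac{\partial\hat w_T}{\partial s_e}\,dm_T-\sum_{T\not\ni e}\hat w_T\,dm_T\Bigr].
\]
Dilating all the $\ell_f$ with $f\in H(T)$ by a common factor dilates $\ell_e$ by that factor, so $\sum_{f\in H(T)}X_f^Ts_e=1$. The bracket therefore vanishes, by \eqref{eq:exchange} with $\Psi=s_e$. \qed

\section{Rigid Blocks and Positivity}\label{sec:pos}

Green's formula expresses the effect of stretching a bond as a nonnegative term plus the effects of dilating certain paths. A path of frozen shape has a single complex degree of freedom, so it acts as one bond in a smaller arrangement. This permits an induction.

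\medskip
\noindent\emph{Proof of Theorem~\ref{thm:pos}:}
We have $B_e(\Phi)=\int u_e'(a)\,b_e(a)\,da$, where
\[
b_e(a)=\sum_{T\ni e}\int_{s_e=a}(X_e^T\Phi)\,\hat w_T\,\frac{d\theta_e}{2\pi}\prod_{h\in T\setminus\{e\}}\frac{ds_h\,d\theta_h}{2\pi}
\]
does not involve $u_e$. We show that $b_e(a)\ge0$ by induction on $|E|$, simultaneously for all spaces, forms, steps and smooth plurisubharmonic functions.

\begin{enumerate}
\item Let $T\ni e$, and fix $\ell_h$ for $h\in T\setminus\{e\}$. On the resulting complex line, $\Phi$ and $\hat w_T$ are smooth functions of $\ell_e\in\CC$. Green's formula on the disk $|\ell_e|<\exp a$ reads
\[
\int_{s_e=a}\hat w_T\,\frac{\partial\Phi}{\partial s_e}\,d\theta_e
=\int_{s_e<a}\bigl(\hat w_T\,\nabla^2\Phi+\nabla\Phi\cdot\nabla\hat w_T\bigr)\,ds_e\,d\theta_e .
\]
Here $\nabla^2\Phi\ge0$, since $\Phi$ is subharmonic on the line. Integrate over the other coordinates, sum over $T$, and use \eqref{eq:exchange}:
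\begin{equation}\label{eq:step}
b_e(a)\ge\sum_{T\not\ni e}\int_{s_e<a}\Bigl(\sum_{f\in H(T)}X_f^T\Phi\Bigr)\hat w_T\,dm_T .
\end{equation}
If $|E|=1$ the sum is empty, which starts the induction.

\item Group the terms of \eqref{eq:step} by the value $H$ of $H(T)$. For a set $H$ that occurs, the bases in its group are exactly those containing $H$. Let $\bar H$ be the set of $f\in E$ such that $\ell_f$ lies in the span of $(\ell_h)_{h\in H}$. Then $\bar H$ contains $e$ and the nonempty set $H$, and $T\cap\bar H=H$ for each $T$ in the group.

\item All terms of the group share the factor
\[
\one\{s_e<a\}\prod_{h\in H}u_h'(s_h)\prod_{h\in\bar H\setminus(H\cup\{e\})}u_h(s_h).
\]
It is nonnegative, depends only on $(\ell_h)_{h\in H}$, and is unchanged when these variables are multiplied by a common phase. We may therefore average the rest of the integrand over that phase. It suffices to show that, for all nonzero complex numbers $(\lambda_h)_{h\in H}$,
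\begin{equation}\label{eq:block}
\sum_{T\supset H}\int\Bigl(\sum_{f\in H}X_f^T\Phi\Bigr)\prod_{h\notin T\cup\bar H}u_h\;\frac{d\phi}{2\pi}\prod_{h\in T\setminus H}u_h'\,\frac{ds_h\,d\theta_h}{2\pi}\ \ge\ 0,
\end{equation}
where the integrand is evaluated at $\ell_h=\ee^{\ii\phi}\lambda_h$ for $h\in H$.

\item Let $V'\subset V$ be the subspace on which $(\ell_h)_{h\in H}$ is a complex multiple of $(\lambda_h)_{h\in H}$. Call the multiplier $\ell_*$; it is a nonzero linear form on $V'$. Put $E'=\{*\}\cup(E\setminus\bar H)$, and restrict $\Phi$ and the forms indexed by $E\setminus\bar H$ to $V'$. The restriction of $\Phi$ is plurisubharmonic. The restricted forms are nonzero, because none of them vanishes on $V_0=\ker\ell_*=\bigcap_{h\in H}\ker\ell_h$.

\item Let $I\subset E\setminus\bar H$. Then $H\cup I$ is a basis for $V$ if and only if the forms indexed by $I$ restrict to a basis of the dual of $V_0$. The same condition says that $\{*\}\cup I$ is a basis for $V'$. Under this correspondence, $\sum_{f\in H}X_f^T$ restricts to $\partial/\partial s_*$ on $V'$, and the constraint $\ell_h=\ee^{\ii\phi}\lambda_h$ becomes $s_*=0$, $\theta_*=\phi$.
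\end{enumerate}
The left side of \eqref{eq:block} is therefore $b_*(0)$ for the family $E'$ on $V'$. Since $|\bar H|\ge2$, we have $|E'|<|E|$, and \eqref{eq:block} holds by the induction hypothesis. \qed

\end{document}
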